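\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\CH}{CH}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fW}{\mathfrak{W}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{question}[theorem]{Question}

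\begin{document}

\title{\normalsize\textbf{RATIONALITY OF DEFORMATIONS OF TORIC VARIETIES}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a smooth proper family with a projective toric fiber is birationally trivial over an \'etale neighborhood of that fiber, in any characteristic. Over an irreducible base of characteristic zero, every geometric fiber is rational, and has the same Grothendieck class and integral Chow motive as the toric one. This answers a question of Hu.
\end{abstract}

\section{Introduction}

Rationality of smooth projective varieties in characteristic zero is preserved by specialization \cite{KT19}, but not by small deformations \cite{HPT18}. The existence of a full exceptional collection is preserved by small deformations, by a theorem of Hu \cite{Hu18}. Smooth projective toric varieties have such collections \cite{Kaw06}, and Hu asked whether all their deformations over an irreducible base are rational \cite[question 7.4]{Hu18}. He regarded them as the likeliest source of an irrational deformation, and hence of a counterexample to Orlov's conjecture that a variety with a full exceptional collection is rational.

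Orlov's conjecture has since been disproved \cite{LZZ26}. The counterexamples found there have torsion in $H^3$, so they are not deformations of toric varieties and they leave Hu's question open. We answer it affirmatively. In fact, a single system of rational coordinates works for the whole family near the toric fiber.

\begin{theorem}\label{thm-I}\emph{($=$ theorem \ref{main}, case (a))}
Let $X$ be a smooth proper scheme over a locally noetherian scheme $S$. Suppose that the fiber over $s_0\in S$ is a projective toric variety of dimension $n$. Then there are an \'etale neighborhood $S'$ of $s_0$, with trivial residue field extension, and an open subscheme $X^\circ\subset X_{S'}$ which meets every fiber and admits an open immersion $X^\circ\hookrightarrow\Aff^n_{S'}$ over $S'$.
\end{theorem}

The base may have positive or mixed characteristic. For example, a variety over a $p$-adic field with good reduction to a projective toric variety is rational over that field. In characteristic zero we also allow $\QQ$-factorial toric fibers that are smooth in codimension two. Neither of these two conditions can be omitted (remark \ref{sharp}).

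The examples of \cite{LZZ26} also show that a full exceptional collection implies neither that the class in $K_0(\mathrm{Var})$ is a polynomial in $\mathbb{L}=[\Aff^1]$, nor that the integral Chow motive is a sum of Lefschetz motives. Deformations of toric varieties have both properties.

\begin{theorem}\label{thm-II}\emph{($=$ corollary \ref{global})}
Let $X$ be a smooth proper scheme over an irreducible noetherian $\QQ$-scheme $S$. Suppose that one geometric fiber is a projective toric variety, with Betti numbers $b_i$. Then every geometric fiber $X_{\bar s}$ has the following properties.
\begin{enumerate}
\item[(i)] It is rational.
\item[(ii)] Its class in the Grothendieck ring of varieties is $\sum_i b_{2i}\mathbb{L}^i$.
\item[(iii)] Its integral Chow motive is the direct sum over $i$ of $b_{2i}$ copies of the $i$-th power of the Lefschetz motive.
\end{enumerate}
\end{theorem}

Let us recall what was known. Smooth toric Fano varieties are rigid, and so are mildly singular ones (\cite{dFH11}, \cite{Tot12}). For a general smooth complete toric variety, Ilten \cite{Ilt11} computed the first order deformations. A basis of them is realized by explicit one-parameter families (\cite{IV12}, \cite{LM16}). The fibers of these families retain a torus action of complexity one, and are rational by construction. An arbitrary deformation combines directions of different weights and may retain no torus action. Such combinations can be obstructed \cite{IT20}, and the deformation space can be singular and reducible \cite{IR24}.

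Our proof needs no description of the deformation space. We write the toric fiber as a GIT quotient of an affine space, and move the polarization in the direction of the canonical class until the quotient becomes empty. This is the toric minimal model program in the form used in \cite{BFK19} and \cite{GW19}. The main point is that every deformation extends across every wall on this path (theorem \ref{extend}). The weight estimate behind this is the one in Teleman's quantization theorem (\cite{Tel00}, \cite{HL15}), applied to the tangent sheaf. Interior walls do not change the birational type of the deformed variety. The last wall exhibits it, birationally, as the product of a projective space and a deformation of a smaller toric quotient, so we can use induction. Equivariant deformations of the Cox torsor also appear in \cite{IR24}, and the extension of a minimal model program from one fiber to a family is the theme of \cite{dFH11}.

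We do not prove that the fibers far from the toric one have full exceptional collections. We also do not treat non-projective toric varieties.

Section 2 describes the walls. In section 3 we extend deformations across them and algebraize the result. Theorems \ref{thm-I} and \ref{thm-II} are proved in sections 4 and 5. Section 6 lists some remaining questions.\\

\noindent\textbf{Notations}\quad
Toric varieties are normal and split. Throughout, $\Lambda$ is a complete noetherian local ring with maximal ideal $\fm$ and residue field $\Bbbk$, and $\Lambda_\nu=\Lambda/\fm^{\nu+1}$. The tangent sheaf is denoted by $\Theta$, and the degree zero part of a graded module $H$ by $H_0$. For a local ring $(A,\fm_A)$, we write $A(t_1,\dots,t_d)$ for the localization of $A[t_1,\dots,t_d]$ at the prime ideal generated by $\fm_A$.

\section{Weight systems and walls}

In this section we fix notation for toric quotients, following \cite[chapter 14]{CLS11}. All schemes in this section are defined over $\ZZ$, and a subscript denotes base change.

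\subsection{Toric quotients}

\begin{definition}
A \emph{weight system of rank $\rho$} is a finitely generated abelian group $M$ of rank $\rho$, together with elements $\chi_1,\dots,\chi_N$ which span $M_\QQ$ and on which some linear form is strictly positive.
\end{definition}

Grade $\ZZ[x_1,\dots,x_N]$ by $\deg x_i=\chi_i$. Then the diagonalizable group $T=\Spec\ZZ[M]$ acts on $V=\Aff^N$. For $I\subset\{1,\dots,N\}$, let $C_I\subset M_\QQ$ be the cone generated by the $\chi_i$ with $i\in I$, and let
\[
V_I=\{v\in V: x_i(v)\neq 0\text{ for all }i\in I\}.
\]
Put $C=C_{\{1,\dots,N\}}$ and $\supp v=\{i:x_i(v)\ne0\}$. For $\theta\in M_\QQ$, choose $\tilde\theta\in M$ mapping to a positive multiple of $\theta$, and set
\[
V(\theta)=\{v:\theta\in C_{\supp v}\},\qquad
Q(\theta)=\Proj\bigoplus_{m\geq0}\ZZ[x]_{m\tilde\theta}.
\]
These schemes are nonempty exactly when $\theta\in C$. The natural map $q:V(\theta)\to Q(\theta)$ is a good quotient, compatible with any base change.

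We call $V_I$ a \emph{chart} of $V(\theta)$ if $\theta$ is a combination of the $\chi_i$, $i\in I$, with strictly positive coefficients. The charts cover $V(\theta)$. Each chart is the preimage of the affine open subset $\Spec\cO(V_I)_0$ of $Q(\theta)$.

For $\theta\in C$, the scheme $Q(\theta)$ is projective and toric. If $F$ is the set of indices of the weights in the smallest face of $C$ containing $\theta$, then the open torus of $Q(\theta)$ has character lattice
\begin{equation}\label{lattice}
L_F=\ker(\ZZ^F\to M).
\end{equation}

\begin{definition}
A \emph{wall} is a hyperplane of $M_\QQ$ spanned by weights. A point is \emph{generic} if it lies on no wall. The walls divide the set of generic points into open convex cones, the \emph{chambers}.
\end{definition}

The set $V(\theta)$ is constant on each chamber. For generic $\theta\in C$ the stabilizers on $V(\theta)$ are finite, and $q$ is a geometric quotient. In rank one the only wall is $\{0\}$. In rank zero we have $N=0$, and $V(0)=Q(0)=\Spec\ZZ$.

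\subsection{Walls}

A \emph{wall point} is a point $\theta_0\in C$ lying on exactly one wall, together with a homomorphism $\lambda:M\to\ZZ$ defining that wall. We use the following notation for a wall point.
\begin{itemize}
\item $I_+$, $I_0$, $I_-$ are the sets of $i$ with $\lambda(\chi_i)$ positive, zero, negative.
\item $\theta_\pm$ are points in the two chambers adjacent to $\theta_0$, with $\pm\lambda(\theta_\pm)>0$.
\item $W=V(\theta_0)$ and $U_\pm=V(\theta_\pm)$.
\item $M'=\ker\lambda$. With the weights $\chi_i$, $i\in I_0$, it is a weight system of rank $\rho-1$. Its semistable locus for $\theta_0$ is denoted by $Z\subset\Aff^{I_0}$, and may be empty.
\end{itemize}
The point $\theta_0$ is generic for the system $M'$. Indeed, a wall of $M'$ through $\theta_0$, together with a weight outside $M'$, would span a second wall of $M$ through $\theta_0$.

\begin{lemma}\label{wall}
We have $U_\pm\subset W$, and
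\[
W\setminus U_\pm=W\cap\{x_i=0\text{ for all }i\in I_\pm\}=Z\times\Aff^{I_\mp}.
\]
Both complements lie in the open subset $Z\times\Aff^{I_+}\times\Aff^{I_-}$ of $W$. Moreover, $U_-=\emptyset$ if and only if $I_-=\emptyset$.
\end{lemma}

\begin{proof}
We may take $\theta_\pm$ arbitrarily close to $\theta_0$. The cones $C_I$ are closed, so $U_\pm\subset W$.

Let $v\in W$ and $I=\supp v$. Write $\theta_0$ as a strictly positive combination of linearly independent weights $\chi_j$, $j\in J\subset I$. Since $\theta_0$ lies on only one wall, either $|J|=\rho$, or $|J|=\rho-1$ and $J\subset I_0$. If $I$ contains some $i\in I_+$, then in both cases $\theta_+\in C_{J\cup\{i\}}$, so $v\in U_+$.

If instead $I\cap I_+=\emptyset$, then $\lambda\le0$ on $C_I$. Hence $\theta_+\notin C_I$, and the condition $\theta_0\in C_I$ is equivalent to $\theta_0\in C_{I\cap I_0}$. This proves the formula for $U_+$, and the one for $U_-$ is symmetric. The last assertion follows because $W$ contains the open torus of $V$.
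\end{proof}

Put $\kappa=\chi_1+\dots+\chi_N$. For the Cox presentation of a toric variety this is the anticanonical class. We call the passage from $\theta_+$ to $\theta_-$ a \emph{$K$-negative crossing} if $\lambda(\kappa)>0$.

\begin{lemma}\label{path}
Let $\rho\ge1$. From any chamber in $C$, a finite sequence of $K$-negative crossings leads to a chamber outside $C$.
\end{lemma}

\begin{proof}
For two distinct walls $H,H'$, the subspace $(H\cap H')+\QQ\kappa$ of $M_\QQ$ is proper. Choose $\theta$ in the given chamber outside all these subspaces. Then the ray $\theta-s\kappa$, $s\ge0$, meets the walls one at a time. It eventually leaves $C$, since a linear form that is positive on the weights is positive on $\kappa$.

Suppose the ray meets a wall at $s=s_0>0$. Choose the sign of its equation $\lambda$ so that $\lambda(\theta)>0$. Then the ray passes from $\lambda>0$ to $\lambda<0$, and $\lambda(\kappa)=\lambda(\theta)/s_0>0$.
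\end{proof}

\section{Deformation across a wall}

\subsection{Existence of extensions}

\begin{definition}
A \emph{toric open subset} of $V_\Bbbk$ is a union $U$ of subsets $(V_I)_\Bbbk$. A \emph{deformation} $\fU$ of $U$ is a sequence of flat $\Lambda_\nu$-schemes $U_\nu$ with $T$-action, with $U_0=U$ and with equivariant isomorphisms $U_{\nu+1}\otimes\Lambda_\nu\cong U_\nu$.
\end{definition}

A deformation restricts to any smaller toric open subset. Every deformation of $(V_I)_\Bbbk$ is trivial: a trivialization is obtained by lifting the coordinates $x_i$ to homogeneous functions.

\begin{lemma}\label{criterion}
Let $U\subset U'$ be toric open subsets of $V_\Bbbk$ with $H^2_{U'\setminus U}(U',\Theta)_0=0$. Then every deformation of $U$ is the restriction of a deformation of $U'$.
\end{lemma}

\begin{proof}
Put $J=\fm^{\nu+1}/\fm^{\nu+2}$. On a subset $(V_I)_\Bbbk$, graded automorphisms lift from $\Lambda_\nu$ to $\Lambda_{\nu+1}$, again by lifting coordinates. Two lifts differ by an element of $H^0((V_I)_\Bbbk,\Theta)_0\otimes J$. The usual \v{C}ech argument therefore applies equivariantly. The obstruction to lifting $U_\nu$ lies in $H^2(U,\Theta)_0\otimes J$. When it vanishes, the isomorphism classes of liftings form a torsor under $H^1(U,\Theta)_0\otimes J$. The same holds for $U'$, compatibly with restriction.

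By hypothesis, $H^j(U',\Theta)_0\to H^j(U,\Theta)_0$ is surjective for $j=1$ and injective for $j=2$. Suppose that $U'_\nu$ extends $U_\nu$. Its obstruction restricts to that of $U_\nu$, which is zero. So $U'_\nu$ lifts. By surjectivity on $H^1$, we can choose a lifting whose restriction is isomorphic to $U_{\nu+1}$ as a lifting of $U_\nu$. We conclude by induction on $\nu$.
\end{proof}

\begin{theorem}\label{extend}
At a $K$-negative crossing, every deformation of $(U_+)_\Bbbk$ extends to a deformation of $W_\Bbbk$.
\end{theorem}

\begin{proof}
We work over $\Bbbk$, and put $D=W\setminus U_+$. By lemma \ref{wall}, excision and the K\"unneth formula,
\[
H^*_D(W,\cO)=H^*(Z,\cO)\otimes\Bbbk[x_i:i\in I_-]\otimes H^*_{\{0\}}(\Aff^{I_+},\cO).
\]
Apply $\lambda$ to the degrees occurring in the three factors. On the first factor the value is $0$, and on the second it is at most $0$. The third factor has a basis of monomials $\prod_{i\in I_+}x_i^{-e_i}$ with all $e_i\ge1$. On it the value is at most $-\sum_{i\in I_+}\lambda(\chi_i)$.

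The sheaf $\Theta$ is free on the $\partial/\partial x_j$, of degrees $-\chi_j$, and
\[
\lambda(-\chi_j)\le-\sum_{i\in I_-}\lambda(\chi_i)\qquad\text{for every }j.
\]
Hence every degree $\chi$ occurring in $H^*_D(W,\Theta)$ satisfies $\lambda(\chi)\le-\lambda(\kappa)<0$. So $H^*_D(W,\Theta)_0=0$, and lemma \ref{criterion} applies.
\end{proof}

\subsection{Algebraization}

Formal triviality on an open subset says nothing about the generic fiber of a family. To draw birational conclusions, we need algebraic models of the intermediate quotients.

\begin{construction}\label{alg}
Let $\theta\in C$, not necessarily generic, and let $\fU=(U_\nu)$ be a deformation of $V(\theta)_\Bbbk$. Consider the $M$-graded sheaf $\cR_\nu=q_*\cO_{U_\nu}$ on the topological space $Q(\theta)_\Bbbk$. Since $\fU$ is trivial on each chart, we obtain the following.
\begin{itemize}
\item The degree zero part of $\cR_\nu$ defines a flat proper $\Lambda_\nu$-scheme $Y_\nu$.
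\item Each graded piece of $\cR_\nu$ is coherent on $Y_\nu$ and flat over $\Lambda_\nu$.
\item For a sufficiently divisible $m>0$, independent of $\nu$, the piece of degree $m\tilde\theta$ is an ample line bundle.
\end{itemize}
These data are compatible with reduction. By Grothendieck's theorems \cite[5.1.4, 5.4.1, 5.4.5]{EGAIII}, they come from a projective $\Lambda$-scheme $Y(\fU)$ and a graded algebra $\cR(\fU)=\bigoplus_{\chi\in M}\cR_\chi$ on it with coherent pieces. This pair is unique up to unique isomorphism.

By properness, every point of $Y(\fU)$ specializes to the closed fiber. The local criterion for flatness then shows that all $\cR_\chi$, including $\cR_0=\cO$, are flat over $\Lambda$. Finitely many graded pieces generate the algebra $\cR/\fm\cR$, and by Nakayama's lemma the same pieces generate $\cR$. Thus
\[
E(\fU)=\Spec_{Y(\fU)}\cR(\fU)
\]
is of finite type over $\Lambda$. For the trivial deformation, $E(\fU)\to Y(\fU)$ is $V(\theta)_\Lambda\to Q(\theta)_\Lambda$.
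\end{construction}

\begin{lemma}\label{model}
Let $y$ be a point of the closed fiber $Q(\theta)_\Bbbk$ of $Y(\fU)$, and put $A=\cO_{Y(\fU),y}$. There are a $\Lambda$-morphism $\Spec A\to Q(\theta)_\Lambda$, which is the canonical one modulo $\fm$, and a $T$-equivariant isomorphism
\[
E(\fU)\times_{Y(\fU)}\Spec A\cong V(\theta)_\Lambda\times_{Q(\theta)_\Lambda}\Spec A .
\]
\end{lemma}

\begin{proof}
Choose a chart $V_I$ whose image contains $y$, and put $B=\Lambda[x][x_i^{-1}:i\in I]$. Then $A/\fm A$ and $\cR_y/\fm\cR_y$ are the localizations at $y$ of $B_0/\fm B_0$ and $B/\fm B$.

Lift each $x_i$ to a homogeneous element of $\cR_y$. For $i\in I$, its product with a homogeneous lift of $x_i^{-1}$ lies in $1+\fm A$, so it is a unit. We obtain a graded homomorphism $B\to\cR_y$, and hence homomorphisms $B_0\to A$ and
\[
A\otimes_{B_0}B\to\cR_y .
\]
In each degree the latter is a map of finite $A$-modules which is bijective modulo $\fm$. It is surjective by Nakayama's lemma. Its target is $\Lambda$-flat, so its kernel vanishes modulo $\fm$, and is therefore zero.
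\end{proof}

For the rest of this section, fix a wall point and a deformation $\fW$ of $W_\Bbbk$. Let $\fU_\pm$ be its restrictions to $(U_\pm)_\Bbbk$, and put $\cR=\cR(\fW)$. If $U_\pm$ is empty, so are $E(\fU_\pm)$ and $Y(\fU_\pm)$.

\begin{lemma}\label{compare}
We have
\[
Y(\fU_\pm)=\Proj_{Y(\fW)}\bigoplus_{m\ge0}\cR_{m\tilde\theta_\pm},
\]
and $E(\fU_\pm)$ is the open subset of $E(\fW)$ where some local section of some $\cR_{m\tilde\theta_\pm}$, $m>0$, does not vanish. In particular, over each local ring of $Y(\fW)$, the morphisms
\[
E(\fU_\pm)\hookrightarrow E(\fW),\qquad p_\pm:Y(\fU_\pm)\to Y(\fW)
\]
are base changes of $U_\pm\hookrightarrow W$ and $Q(\theta_\pm)\to Q(\theta_0)$.
\end{lemma}

\begin{proof}
Denote the displayed Proj by $Y_\pm$ and the open subset by $E_\pm$. Then $Y_\pm$ is proper over $\Lambda$. The morphism $E_\pm\to Y_\pm$ is affine, and the corresponding algebra has coherent graded pieces. Both constructions commute with reduction modulo $\fm^{\nu+1}$.

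Let $v$ be a point of the closed fiber in a chart $V_I$ of $W$. It belongs to $E_\pm$ exactly when $\theta_\pm\in C_{\supp v}+\sum_{i\in I}\QQ\chi_i$. This is equivalent to $\theta_\pm+m\theta_0\in C_{\supp v}$ for $m\gg0$. The point $\theta_\pm+m\theta_0$ lies in the chamber of $\theta_\pm$, so the closed fiber of $E_\pm$ is $(U_\pm)_\Bbbk$.

The reductions of $E_\pm\to Y_\pm$ are thus $\fU_\pm$ and its quotient. The first assertion follows from the uniqueness in construction \ref{alg}. The second follows from lemma \ref{model}, because every local ring of $Y(\fW)$ is a localization of a local ring at a point of the closed fiber.
\end{proof}

Let $\Gamma\subset M'$ be a subgroup of finite index. Define $\fW^\Gamma\subset\fW$ by the ideal generated, on each chart, by the homogeneous functions whose degree is not in $\Gamma$.

\begin{lemma}\label{fixed}
If $\fW^\Gamma$ is nonempty, then the weights lying in $\Gamma$ form a weight system of rank $\rho-1$ for which $\theta_0$ is generic, and $\fW^\Gamma$ is a deformation of its semistable locus. Moreover:
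\begin{enumerate}
\item[(i)] $E(\fW^\Gamma)\subset E(\fW)$ is cut out by the $\cR_\chi$ with $\chi\notin\Gamma$, and $Y(\fW^\Gamma)\subset Y(\fW)$ is cut out by $\sum_{\chi\notin\Gamma}\cR_\chi\cR_{-\chi}$;
\item[(ii)] if $I_-=\emptyset$, then $Y(\fW^{M'})=Y(\fW)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a trivialized chart, the ideal is generated by the $x_i$ with $\chi_i\notin\Gamma$. So $\fW^\Gamma$ is flat, and its closed fiber is the stated semistable locus. If it is nonempty, then $\theta_0$ lies in the cone of the weights in $\Gamma$. As $\theta_0$ is generic for $M'$, these weights span $M'_\QQ$, and $\theta_0$ is generic for them.

The subschemes described in (i) have the required reductions, so (i) follows from the uniqueness in construction \ref{alg}. If $I_-=\emptyset$, every chart $V_I$ of $W$ has $I\subset I_0$. Thus $\cR_\chi=0$ whenever $\lambda(\chi)<0$. For $\Gamma=M'$ the second ideal in (i) is then zero, which gives (ii).
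\end{proof}

\section{Birational triviality}

For a $\Lambda$-scheme $Y$ with integral closed fiber, let $\cO_\eta(Y)$ denote the local ring of $Y$ at the generic point of that fiber.

\begin{lemma}\label{step}
In the situation of lemma \ref{compare}, suppose that $U_\pm\ne\emptyset$. Then
\[
\cO_\eta(Y(\fU_\pm))\cong\cO_\eta(Y(\fW))(t_1,\dots,t_d),\qquad
d=\dim Q(\theta_\pm)_\Bbbk-\dim Q(\theta_0)_\Bbbk .
\]
If both $U_+$ and $U_-$ are nonempty, then $d=0$.
\end{lemma}

\begin{proof}
Put $A=\cO_\eta(Y(\fW))$. The morphism $\Spec A\to Q(\theta_0)_\Lambda$ of lemma \ref{model} sends the closed point into the open torus. It therefore factors through that torus.

By \eqref{lattice}, the torus of $Q(\theta_\pm)$ has character lattice $L=\ker(\ZZ^N\to M)$, and the torus of $Q(\theta_0)$ has character lattice $L\cap\ZZ^F$. The quotient of these lattices embeds in $\ZZ^N/\ZZ^F$, so it is free. Hence the first torus is the product of the second and $\mathbb{G}_m^d$.

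By lemma \ref{compare}, $\mathbb{G}_{m,A}^d$ is an open subscheme of $Y(\fU_\pm)\times_{Y(\fW)}\Spec A$. It contains the generic point of the closed fiber, and its local ring there is $A(t_1,\dots,t_d)$. Finally, if both $\theta_+$ and $\theta_-$ lie in $C$, then $\theta_0$ is interior to $C$, and the two lattices agree.
\end{proof}

\begin{theorem}\label{birational}
For any weight system, any generic $\theta\in C$ and any deformation $\fU$ of $V(\theta)_\Bbbk$, there is an isomorphism of $\Lambda$-algebras
\[
\cO_\eta(Y(\fU))\cong\Lambda(t_1,\dots,t_{N-\rho}).
\]
\end{theorem}

\begin{proof}
We use induction on $\rho$. For $\rho=0$ we have $Y(\fU)=\Spec\Lambda$.

For $\rho\ge1$, follow a sequence of crossings given by lemma \ref{path}. At each crossing, theorem \ref{extend} extends the current deformation $\fU_+$ to a deformation $\fW$, and we continue with its restriction $\fU_-$. At every crossing but the last, lemma \ref{step} gives
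\[
\cO_\eta(Y(\fU_+))\cong\cO_\eta(Y(\fW))\cong\cO_\eta(Y(\fU_-)).
\]
At the last crossing $U_-$ is empty, so $I_-=\emptyset$. Lemmas \ref{step} and \ref{fixed} give
\[
\cO_\eta(Y(\fU_+))\cong\cO_\eta(Y(\fW^{M'}))(t_1,\dots,t_d).
\]
The induction hypothesis applies to $\fW^{M'}$, and $\Lambda(t)(t')=\Lambda(t,t')$ for any two sets of variables $t,t'$. The total number of variables is $\dim Q(\theta)_\Bbbk=N-\rho$.
\end{proof}

We now return to families of varieties. Let $X_0$ be a projective toric variety over $\Bbbk$ which satisfies one of the following conditions.
\begin{enumerate}
\item[(a)] $X_0$ is smooth.
\item[(b)] $X_0$ is $\QQ$-factorial and smooth in codimension two, and $\mathrm{char}\,\Bbbk=0$.
\end{enumerate}
The classes of the invariant prime divisors form a weight system in $M=\mathrm{Cl}(X_0)$. The ample cone is open in $M_\QQ$, so it contains a generic point $\theta$. By the Cox construction \cite[chapters 5 and 14]{CLS11}, we have $X_0=Q(\theta)_\Bbbk$, and $V(\theta)_\Bbbk\to X_0$ is a $T$-torsor over the smooth locus.

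\begin{lemma}\label{cox}
Every flat proper $\Lambda$-scheme $X$ with closed fiber $X_0$ is isomorphic to $Y(\fU)$ for a deformation $\fU$ of $V(\theta)_\Bbbk$. In case (a), $M$ is free and $E(\fU)\to X$ is a $T$-torsor.
\end{lemma}

\begin{proof}
Put $X_\nu=X\otimes\Lambda_\nu$. By \cite[5.4.1]{EGAIII}, it suffices to find $\fU$ whose quotients $Y_\nu$ are compatibly isomorphic to the $X_\nu$. Since $H^2(X_0,\cO)=0$, every line bundle on $X_0$ lifts successively to all $X_\nu$.

In case (a), $M=\mathrm{Pic}(X_0)$ is free, and the torsor $V(\theta)_\Bbbk\to X_0$ is given by $\rho$ line bundles. Lifting them gives $\fU$. Then $E(\fU)\to X$ is a torsor by lemma \ref{model}.

In case (b), let $X_\nu^{\mathrm{sm}}\subset X_\nu$ be the open subscheme on the smooth locus of $X_0$. The variety $X_0$ is Cohen--Macaulay and its singular locus has codimension at least $3$. Hence $H^1(X_0^{\mathrm{sm}},\cO)=H^1(X_0,\cO)=0$, and a line bundle on $X_0^{\mathrm{sm}}$ has at most one lifting to $X_\nu^{\mathrm{sm}}$, up to isomorphism.

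Let $\mathcal{L}_\nu$ be such a lifting of a line bundle $\mathcal{L}$. Some power $\mathcal{L}^m$ extends to a line bundle on $X_0$, which lifts to every order. By uniqueness, $\mathcal{L}_\nu^m$ lifts to $X_{\nu+1}^{\mathrm{sm}}$. So $m$ kills the obstruction to lifting $\mathcal{L}_\nu$, and in characteristic zero that obstruction vanishes. The group $T_\Bbbk$ is the product of a split torus and a finite \'etale group. Therefore the $T$-torsor $U\to X_0^{\mathrm{sm}}$ lifts to all $X_\nu^{\mathrm{sm}}$.

As $q$ is equidimensional, the complement of $U$ in the smooth variety $V(\theta)_\Bbbk$ has codimension at least $3$. Lemma \ref{criterion} thus extends the deformation of $U$ to a deformation $\fU$ of $V(\theta)_\Bbbk$. The flat deformations $Y_\nu$ and $X_\nu$ agree on $X_0^{\mathrm{sm}}$. Since $X_0$ is normal, both structure sheaves are the direct images of their restrictions to this open subset. Hence $Y_\nu\cong X_\nu$, compatibly.
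\end{proof}

\begin{theorem}\label{main}
Let $X$ be a flat proper scheme over a locally noetherian scheme $S$. Suppose that the fiber over $s_0\in S$ is a projective toric variety of dimension $n$ satisfying (a) or (b). Then there are an \'etale neighborhood $S'$ of $s_0$, with trivial residue field extension, and an open subscheme $X^\circ\subset X_{S'}$ which meets every fiber and admits an open immersion into $\Aff^n_{S'}$ over $S'$.

In particular, all geometric fibers over a Zariski neighborhood of $s_0$ are rational.
\end{theorem}

\begin{proof}
We may assume that $S$ is affine. The family, and the isomorphism of its fiber with a toric variety, descend to a finitely generated subring of $\cO(S)$. So we may assume that $S$ is of finite type over $\ZZ$. Put $\Lambda=\widehat{\cO}_{S,s_0}$.

By lemma \ref{cox} and theorem \ref{birational}, $\cO_\eta(X_\Lambda)\cong\cO_\eta(\Aff^n_\Lambda)$. Both schemes are of finite type over $\Lambda$, so this isomorphism extends to open neighborhoods of the two points. Such a neighborhood is flat over $\Lambda$ and meets the closed fiber. Hence it surjects onto $\Spec\Lambda$.

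Consider the functor which assigns to an $\cO_{S,s_0}$-algebra $B$ the set of pairs consisting of a quasi-compact open subscheme of $X_B$, surjective over $\Spec B$, and an open $B$-immersion of it into $\Aff^n_B$. This functor commutes with filtered colimits \cite[\S 8]{EGAIV}, and it has a point over $\Lambda$. By Artin approximation \cite[theorem 1.12]{Art69}, it has a point over the henselization of $\cO_{S,s_0}$. This point is defined over some $S'$ as in the statement.

The last assertion follows because $S'\to S$ is open and the fibers near $s_0$ are geometrically integral.
\end{proof}

\begin{remark}\label{sharp}
Families of Brauer--Severi varieties show that the \'etale base change is needed.

Neither condition on the singularities in (b) can be omitted. The cubic threefold $x_0x_1x_2=x_3^3$ in $\mathbb{P}^4$ is a $\QQ$-factorial toric variety which is singular in codimension two. It deforms to smooth cubic threefolds, which are irrational \cite{CG72}. The cubic fourfold $x_0x_1x_2=x_3x_4x_5$ is toric and smooth in codimension two, but not $\QQ$-factorial. It deforms to the very general cubic fourfold, which is irrational \cite{KKPY25}.
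\end{remark}

\section{Grothendieck classes and Chow motives}

In this section $M$ is free. This property passes to the weight systems of lemma \ref{fixed}. We fix a homomorphism from $\Lambda$ to a field $K$.

\subsection{The class in the Grothendieck ring}

Fix a wall point. Let $\mathcal{G}$ be the finite set of subgroups $\sum_{j\in J}\ZZ\chi_j$, where $J\subset I_0$ and $\theta_0\in C_J$. They have finite index in $M'$. For $\Gamma\in\mathcal{G}$ put
\[
H_\Gamma=\Spec\ZZ[M/\Gamma],\qquad P_\pm(\Gamma)=(\Aff^{I_\pm}\setminus\{0\})/H_\Gamma .
\]
Let $\fW$ be a deformation of $W_\Bbbk$. For a point $y\in Y(\fW)_K$, let $M_y$ be the group of degrees of homogeneous units in the stalk of $\cR\otimes_\Lambda K$ at $y$. Equivalently, $\chi\in M_y$ if and only if $\cR_\chi\cR_{-\chi}$ generates the unit ideal at $y$. By lemma \ref{fixed},
\begin{equation}\label{strata}
Y(\fW^\Gamma)_K=\{y:M_y\subset\Gamma\}
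\end{equation}
as sets.

\begin{lemma}\label{fibers}
If $M_y\not\subset M'$, then $p_+$ and $p_-$ are isomorphisms over the local ring of $y$. Otherwise $M_y\in\mathcal{G}$, and the reduced fiber of $p_\pm$ over $y$ is $P_\pm(M_y)_{k(y)}$.
\end{lemma}

\begin{proof}
The group $M_y$ is unchanged by local base change. By lemmas \ref{model} and \ref{compare}, it suffices to treat the toric morphisms $Q(\theta_\pm)\to Q(\theta_0)$.

The locus $M_y\subset M'$ is the image of $Z$. By lemma \ref{wall}, it contains the images of $W\setminus U_+$ and $W\setminus U_-$. Over its complement, $U_+$, $U_-$ and $W$ coincide. This proves the first assertion.

Now let $y$ lie in the image of $Z$. The quotient map of $Z$ is geometric, so its reduced fiber over $y$ is a single orbit $O$. Let $J\subset I_0$ be the support of $O$. Then $M_y$ is the group $\Gamma=\sum_{j\in J}\ZZ\chi_j$. The orbit $O$ is a torsor over $k(y)$ under the split torus $T/H_\Gamma$, and hence is trivial.

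A point of $W$ over $y$ has its $I_0$-coordinates in $O$. It cannot have both $x_i\ne0$ and $x_j\ne0$ with $i\in I_+$ and $j\in I_-$. Indeed, for suitable $a,b>0$, the product of $x_i^ax_j^b$ with a Laurent monomial in the $J$-coordinates has degree zero, and it vanishes at $y$. So the reduced fiber of $U_\pm$ over $y$ is $O\times(\Aff^{I_\pm}\setminus\{0\})$. Its quotient by $T$ is $P_\pm(\Gamma)_{k(y)}$.
\end{proof}

\begin{proposition}\label{class}
For generic $\theta\in C$ and any deformation $\fU$ of $V(\theta)_\Bbbk$, we have $[Y(\fU)_K]=[Q(\theta)_K]$ in $K_0(\mathrm{Var}_K)$.
\end{proposition}

\begin{proof}
We use induction on $\rho$, the case $\rho=0$ being trivial. Extend $\fU$ across a sequence of walls as in the proof of theorem \ref{birational}. Consider one of these walls.

For $\Gamma\in\mathcal{G}$, the set $Y_\Gamma=\{y:M_y=\Gamma\}$ is locally closed in $Y(\fW)_K$ by \eqref{strata}. Lemma \ref{fibers} applies to all scheme-theoretic points of $Y_\Gamma$. By spreading out and noetherian induction, $p_\pm$ is piecewise trivial over $Y_\Gamma$, with fiber $P_\pm(\Gamma)_K$. Therefore
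\begin{equation}\label{jump}
[Y(\fU_+)_K]-[Y(\fU_-)_K]=\sum_{\Gamma\in\mathcal{G}}[Y_\Gamma]\,\big([P_+(\Gamma)_K]-[P_-(\Gamma)_K]\big).
\end{equation}

By \eqref{strata}, we have $\sum_{\Gamma'\subset\Gamma}[Y_{\Gamma'}]=[Y(\fW^\Gamma)_K]$, where $\Gamma'$ runs over $\mathcal{G}$. The right side is independent of $\fW$, by lemma \ref{fixed} and the induction hypothesis. These triangular relations determine the classes $[Y_\Gamma]$. So the right side of \eqref{jump} is the same as for the trivial deformation. Summing \eqref{jump} over the walls proves the claim, because the last $U_-$ is empty.
\end{proof}

\subsection{Decomposition of the diagonal}

Say that a $K$-scheme $Y$ of finite type has the \emph{K\"unneth property} if
\[
\CH_*(Y)\otimes\CH_*(Y')\to\CH_*(Y\times Y')
\]
is surjective for every $Y'$ of finite type over $K$. We use the following standard consequences of the localization sequence (cf.\ \cite{Tot14}).
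\begin{itemize}
\item The property passes to open subschemes.
\item It holds for $Y$ if it holds for a closed subscheme and its complement.
\item It passes from the base to the total space of a flat morphism whose fibers, over all points, are affine spaces.
\end{itemize}

\begin{proposition}\label{diagonal}
Let $X$ be a smooth proper $\Lambda$-scheme whose closed fiber is a projective toric variety. Then the class of the diagonal of $X_K$ lies in the image of $\CH_*(X_K)\otimes\CH_*(X_K)$.
\end{proposition}

\begin{proof}
We first show, by induction on $\rho$, that $E(\fU)_K$ has the K\"unneth property for every generic $\theta\in C$ and every deformation $\fU$ of $V(\theta)_\Bbbk$. For $\rho=0$ it is a point. For $\rho\ge1$, extend $\fU$ across a sequence of walls, and consider one of them.

By lemmas \ref{wall} and \ref{compare}, the complement of $E(\fU_-)$ in $E(\fW)$ is the closed subscheme $D$ cut out by the $\cR_\chi$ with $\lambda(\chi)<0$. The part of $\lambda$-degree zero of its algebra is the algebra of $E(\fW^{M'})$. This gives a morphism $D\to E(\fW^{M'})$. By lemma \ref{model}, over each local ring of $Y(\fW)$ it is a base change of $Z\times\Aff^{I_+}\to Z$.

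By induction, $D_K$ has the K\"unneth property. So the property passes from $E(\fU_-)_K$ to $E(\fW)_K$, and then to its open subset $E(\fU_+)_K$. The last $U_-$ is empty, and going back through the walls proves the claim.

By lemma \ref{cox}, some $E(\fU)_K$ is a torsor over $X_K$ under a split torus, given by line bundles $\mathcal{L}_1,\dots,\mathcal{L}_\rho$. For any $Y'$, the group $\CH_*(E(\fU)_K\times Y')$ is the quotient of $\CH_*(X_K\times Y')$ by the images of the operators $c_1(\mathcal{L}_j)$. The image of $\CH_*(X_K)\otimes\CH_*(Y')$ surjects onto this quotient, and is stable under these operators. They commute and are nilpotent, so this image is all of $\CH_*(X_K\times Y')$. Now take $Y'=X_K$.
\end{proof}

\subsection{The remaining fibers}

We use three specialization results. Let $F$ be a field of characteristic zero, and let $\mathcal{X}$ be a smooth proper scheme over $F[[t]]$ with geometrically connected fibers.
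\begin{enumerate}
\item[(S1)] If the generic fiber is rational, so is the special fiber \cite{KT19}.
\item[(S2)] There is a ring homomorphism $K_0(\mathrm{Var}_{F((t))})\to K_0(\mathrm{Var}_F)$ sending the class of the generic fiber of every such $\mathcal{X}$ to that of its special fiber \cite{NS19}. In particular, it sends $\mathbb{L}$ to $\mathbb{L}$.
\item[(S3)] Specialization of Chow groups preserves exterior products and the class of the diagonal \cite[\S 20.3]{Ful98}.
\end{enumerate}

\begin{corollary}\label{global}
Under the hypotheses of theorem \ref{thm-II}, every geometric fiber satisfies (i), (ii) and (iii).
\end{corollary}

\begin{proof}
Consider the following property of a fiber, in place of (iii):
\begin{enumerate}
\item[(iii$'$)] the class of the diagonal is a sum of exterior products.
\end{enumerate}
It implies that the motive is a direct summand of a finite sum of powers of the Lefschetz motive, and hence is itself such a sum. The multiplicities are the $\ell$-adic Betti numbers, which are constant in the family. Thus (iii$'$) implies (iii).

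Each of (i), (ii), (iii$'$) involves finitely many data. If it holds over some extension of a field, then by spreading out and specializing it holds over a finite extension.

We may assume that $S$ is reduced, with generic point $\xi$. The toric structure on the given geometric fiber is defined over a finite separable extension of the residue field. So there is an \'etale $S$-scheme with a point whose fiber is toric. Let $\Lambda$ be the complete local ring at that point. By flatness, $\Lambda$ has a prime ideal over $\xi$. Let $K$ be its residue field.

By theorem \ref{main}, lemma \ref{cox} and propositions \ref{class} and \ref{diagonal}, the variety $X_K$ satisfies (i), (ii) and (iii$'$). Hence so does $X_{K'}$ for a finite extension $K'$ of $k(\xi)$.

For any other point $s\in S$, choose a discrete valuation ring with fraction field $K'$ which dominates $\cO_{S,s}$. Its completion has the form $F[[t]]$, with $F$ an extension of $k(s)$. By (S1), (S2) and (S3), the three properties hold for $X_s\otimes_{k(s)}F$. They therefore hold for the geometric fiber over $s$.
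\end{proof}

\section{Open problems}

Theorems \ref{thm-I} and \ref{thm-II} leave the following questions.

\begin{enumerate}
\item The quantum cohomology of a smooth projective complex toric variety is generically semisimple \cite{Iri07}. So Dubrovin's conjecture, in the form discussed in \cite{Hu18}, predicts a full exceptional collection on every fiber of a smooth projective family containing it. This is known near the toric fiber by \cite{Kaw06} and \cite{Hu18}.
\begin{question}
In a smooth projective complex family over a connected base with a toric fiber, does every fiber have a full exceptional collection? Is every fiber rational, even when the base is reducible?
\end{question}
Our method would require a counterpart of theorem \ref{extend} for specializations.

\item Projectivity of the toric fiber is used to produce the path of lemma \ref{path}.
\begin{question}
Does theorem \ref{thm-I} hold for smooth complete toric varieties?
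\end{question}

\item A smooth projective complex variety with a torus action with finitely many fixed points is rational, by the Bia\l ynicki-Birula decomposition.
\begin{question}
Are all small deformations of such a variety rational?
\end{question}
\end{enumerate}

\end{document}
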